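# The strong ratio limit property fails on a Cayley graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group with a Cayley graph on which simple random walk is aperiodic but the ratio $p_n(e,x)/p_n(e,e)$ does not converge. This gives a negative answer to the question whether random walks on groups have the strong ratio limit property. We also disprove Davies' heat kernel conjecture for normal covers of closed Riemannian manifolds.

## 1. Introduction

An aperiodic random walk on a group has the *strong ratio limit property* (SRLP) if $p_n(e,x)/p_n(e,e)$ converges for every $x$. Davies [Da] conjectured the Riemannian analogue: $p_t(x,y)/p_t(z,z)$ converges as $t\to\infty$.

**Previous results.** SRLP holds for symmetric walks on amenable groups (Avez [Av]). It holds for finitely supported symmetric walks on hyperbolic groups (Gouëzel [Go]), and for large classes of walks on relatively hyperbolic groups (Dussaule [Du]). Whether it holds on every group is recorded as open by Dor-On, Dussaule and Gekhtman [DDG], and again in 2026 by Dor-On, Gekhtman and Prudnikov [DGP]. Their ratio-limit boundary is therefore defined either by assuming SRLP or by using an ultrafilter.

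Ledrappier and Lim [LL] proved Davies' conjecture for universal covers of closed negatively curved manifolds. Kozma [Ko] found a graph counterexample, and Li [Li] recently gave Riemannian ones. In those examples two regions of the space are built differently at infinitely many scales, and $p_t(x,x)/p_t(y,y)$ oscillates. On a Cayley graph this last ratio is identically $1$.

**New results.**

**Theorem 1.** There is a finitely presented group $\Gamma$ with a finite symmetric generating set such that simple random walk is aperiodic and $p_n(e,x)/p_n(e,e)$ fails to converge for some $x\in\Gamma$. SRLP also fails for the continuous-time walk on this Cayley graph.

**Theorem 2.** There is a connected normal Riemannian cover of a closed manifold on which $p_t(x,y)/p_t(z,z)$ fails to converge for some $x,y,z$.

The cover in Theorem 2 is not simply connected, and we do not settle the case of universal covers.

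Call a probability measure $\mu$ on a group *standard* if it is symmetric, finitely supported, generating and rational-valued, and $\mu(e)>1/2$. If $\rho_\mu$ is its spectral radius, put
$$a_\mu(n)=-\log\big(\rho_\mu^{-n}\mu^{*n}(e)\big).$$
By the spectral theorem, $a_\mu$ is concave, nondecreasing and $o(n)$, with $a_\mu(0)=0$. Finite presentability in Theorem 1 comes from the following result.

**Theorem 3.** Let $H$ be a finitely generated, recursively presented amenable group with a standard measure $\mu$. There is a finitely presented group $W$ with a standard measure $\omega$ such that $a_\omega(n)\asymp a_\mu(n)+\log n$ for large $n$.

**Method.** Our use of products and bound states echoes an idea of Mazzeo and Vasy [MV]. They write the resolvent of a product as an integral over the spectral parameter of one factor and locate where the integral concentrates. When that location crosses a critical value, an $L^2$ bound state of one factor takes over and changes the limit of the normalized kernel.

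We use walks $\mu=\frac12(T_1\otimes P_1\otimes1+T_2\otimes1\otimes P_2)$ on a product $Q\times G_1\times G_2$. If $dN_i$ is the spectral measure of $P_i$, then
$$\mu^{*n}(e)=\iint\Big(\frac{s_1T_1+s_2T_2}2\Big)^{*n}(e)\,dN_1(s_1)\,dN_2(s_2).\tag{1}$$
We take $Q=\mathbb Z^7*\mathbb Z^7$, one of Cartwright's examples [Ca]. It has a bound state on the coset space of each free factor, and the two have the same energy when $s_1=s_2$. The factors $G_1,G_2$ push the integral alternately to the two sides of that line, so the bound states dominate in turn. Alternating dominance is also the principle of [Ko].

## 2. Preliminaries

A finite measure $\xi$ on a group $G$, of mass $|\xi|$, acts on $\ell^2(G)$ by $\xi F(x)=\sum_s\xi(s)F(xs)$. Operators commuting with left translations have the trace $\tau(X)=\langle X\delta_e,\delta_e\rangle$. Such an operator on a subgroup acts on each of its left cosets, with the same trace. For $X\ge0$ put $N_X(\eta)=\tau(1_{[0,\eta]}(X))$. We use the standard fact that projections satisfy
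$$\operatorname{ran}E\cap\ker\Pi=0\ \Longrightarrow\ \tau(E)\le\tau(\Pi).\tag{2}$$
In particular, $0\le X\le X'$ implies $N_{X'}\le N_X$.

Let $T_0$ be uniform on $\{\pm1\}^7$. Let $\Lambda\cong\mathbb Z^7$ be the lattice generated by its support, and put $T=(\delta_0+T_0)/2$. Then $T\ge0$ as an operator, and $T^{*k}(0)\asymp k^{-7/2}$. Let $u_k$ be the probability that the $T$-walk first returns to $0$ at time $k$, and let $q=\sum u_k$. Then
$$\tfrac12<q<1,\qquad \sum k^2u_k<\infty,\qquad\tau\big((1-T)^{-2}\big)<\infty.$$

Let $f(y)$ be the probability of hitting $0$ from $y$, with $f(0)=1$. Thus $Tf=f$ off $0$, and $Tf(0)=q$. Since $f$ is at most the Green function of $T_0$,
$$m:=\sum_{y\ne0}f(y)^2\le\sum_{n\ge1}(2n+1)T_0^{*2n}(0)\le\sum_{n\ge1}3n(\pi n)^{-7/2}<\tfrac14.\tag{3}$$

## 3. Two solvable groups

Let $G=U\rtimes\mathbb Z^k$ be generated by $\mathbb Z^k$ and an involution $s\in U$, and suppose $G$ is amenable. Let $\mu$ be a standard measure supported on $e$, $s$, and the basis vectors and their inverses. Then $\rho_\mu=1$; write $a_G=a_\mu$. Let $U_r$ be the subgroup generated by the $xsx^{-1}$ with $x\in\mathbb Z^k$, $|x|_\infty\le r$.

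Part (b) of the next lemma is a return-probability form of a known isoperimetric inequality; see [EZ, Corollary 1.2] and the references there.

**Lemma 4.**

(a) $a_G(n)\le\log|U_r|+k\log(2r+1)+Cn/r^2$.

(b) If the ball of radius $r$ contains a basis of a subgroup $\mathbb F_2^N$, then $a_G(n)\ge\min(cn/r^2,\ N/8-1)$.

*Proof.* (a) Put $\psi(ux)=1_{U_r}(u)(r-|x|_\infty)_+$. This function is invariant under right multiplication by $s$, and hence $\langle\mu\psi,\psi\rangle\ge e^{-C/r^2}\|\psi\|^2$. By Jensen's inequality and $\mu^{*n}(g)\le\mu^{*n}(e)$,
$$e^{-Cn/r^2}\|\psi\|^2\le\langle\mu^n\psi,\psi\rangle\le\mu^{*n}(e)\,|\operatorname{supp}\psi|\,\|\psi\|^2 .$$

(b) Let $\xi$ be the unit vector proportional to $\mu^{n/2}\delta_e$. Then $\varphi(g):=\mu^{*n}(g)/\mu^{*n}(e)=\langle g\xi,\xi\rangle$. Concavity gives
$$\sum_g\mu(g)\|g\xi-\xi\|^2=2\big(1-e^{a_G(n)-a_G(n+1)}\big)\le 2a_G(n)/n.$$
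Hence $1-\varphi(g)\le C|g|^2a_G(n)/n$.

Suppose $a_G(n)\le cn/r^2$ with $c$ small. Then $\varphi\ge3/4$ on the given basis. On $\mathbb F_2^N$, the function $\varphi$ is the Fourier transform of a probability measure on $\{0,1\}^N$, whose mean Hamming weight is thus at most $N/8$. At least half its mass lies on vectors of weight at most $N/4$, and there are at most $e^{0.563N}$ of these. Each atom has mass at most $2^{-N}\sum_{g\in G}\varphi(g)=2^{-N}e^{a_G(n)}$. Therefore $a_G(n)\ge N/8-1$. ∎

**A regular group.** Following Baumslag [Ba], let
$$B=\mathbb F_2[x_i^{\pm1},(1+x_i)^{-1}:i=1,2,3]\rtimes\mathbb Z^6.$$
The basis of $\mathbb Z^6$ acts by multiplication by $x_i$ and $y_i=1+x_i$, and $s$ is the ring element $1$.

The group $B$ is finitely presented. By Bieri and Strebel [BS], it suffices to find, for each nonzero homomorphism $\chi:\mathbb Z^6\to\mathbb R$, a group ring element that acts as the identity and is supported in $\{\chi>0\}$ or in $\{\chi<0\}$. For some $i$, the function $\chi$ has a unique minimum or a unique maximum on $\{1,x_i,y_i\}$. Divide the relation $1+x_i+y_i=0$ by that term.

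Here $\dim U_r\le(4r+1)^3$, and the ball of radius $Cr$ contains $r^3$ distinct monomials in the $x_i$. Lemma 4 with $r\asymp n^{1/5}$ gives
$$a_B(n)\asymp n^{3/5},\qquad a_B(n+1)-a_B(n)\ge cn^{-2/5}.\tag{4}$$
The second bound follows from the first by concavity, comparing $a_B(n)$ with $a_B(Cn)$ for large $C$.

**An irregular group.** This is a variant of the groups of P. Hall and of Erschler and Zheng [EZ]. Let $R_j=2^{j!}$. Call a pair $x<y$ in $\mathbb Z^2$, ordered lexicographically, *active* if $|x-y|_\infty\in\bigcup_j[R_j,2R_j]$.

Let $V$ be the $\mathbb F_2$-space with basis $b_x$, $x\in\mathbb Z^2$. Let $Z$ be the $\mathbb F_2$-space with basis $c_{xy}$ indexed by active pairs. Define a bilinear map by $\beta(b_x,b_y)=c_{xy}$ for active pairs $x<y$, and $0$ otherwise. Give $U=V\times Z$ the product
$$(v,z)(v',z')=(v+v',\,z+z'+\beta(v,v')).$$
Let $H=U\rtimes\mathbb Z^2$, where $\mathbb Z^2$ translates indices, and let $s=b_0$. We have $[b_x,b_y]=c_{xy}$ for active pairs. The group $H$ is solvable, and its normal form solves the word problem, so it is recursively presented.

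For $r=\lfloor R_j/3\rfloor$, active pairs in the box of radius $r$ have distance at most $2R_{j-1}$. Thus $\log|U_r|\le CR_j^2R_{j-1}^2$. On the other hand, the ball of radius $CR_j$ contains $R_j^4$ of the elements $c_{xy}$. Lemma 4 gives, for large $j$,
$$a_H(R_j^4)\le CR_j^{2+2/j},\qquad a_H(R_j^6)\ge cR_j^4.\tag{5}$$
The exponents $1/2$ and $2/3$ in (5) lie on either side of the exponent $3/5$ in (4).

## 4. Proof of Theorem 3

In this section $H$ is any group as in Theorem 3. By Olshanskii [Ol, Theorem 3], $H$ embeds in a finitely presented group $D$ so that the two word metrics are bi-Lipschitz on $H$. Let $\nu$ be uniform on a finite symmetric generating set of $D$ containing $\operatorname{supp}\mu$. Put
$$A=H\times\Lambda,\qquad W=A*_HD,\qquad P=T+\varepsilon\nu,\qquad\omega=\frac{\delta_e+P}{2+\varepsilon},$$
where $\varepsilon>0$ is small and rational.

The group $W$ is finitely presented: it is $D*\Lambda$ modulo the commutators of generators of $H$ with generators of $\Lambda$. The measure $\omega$ is standard. We compare the top of the spectrum of $P$ with the bottom of the spectrum of a product Laplacian on $A$. The argument is an operator-valued form of the usual resolvent calculation on free products [Wo, §9].

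Put $q_1=(1+q)/2$ and assume $\varepsilon\le(1-q_1)/2$.

### Step 1: a fixed point

Write $m_2(\xi)=\sum\xi(g)|g|_D^2$. For nonnegative measures,
$$m_2(\xi_1*\dots*\xi_k)\le k\sum_im_2(\xi_i)\prod_{j\ne i}|\xi_j|.\tag{6}$$
Let $\mathcal K$ be the set of symmetric nonnegative measures $\kappa$ on $H$ with $|\kappa|\le1$ and $m_2(\kappa)\le1$. It is closed in $\ell^1(H)$. For $\kappa\in\mathcal K$ define
$$z=1+|\kappa|,\qquad b=z-\kappa,\qquad\sigma=\sum_{k\ge1}u_kb^{1-k},\qquad R=\sigma+\varepsilon\nu.$$

The inverse $b^{-1}=\sum_iz^{-i-1}\kappa^{*i}$ is a probability measure. Thus $|\sigma|=q$ and $|R|\le q_1$. Since $|\kappa|/z\le1/2$, (6) bounds $m_2(b^{-1})$ uniformly. As $\sum k^2u_k<\infty$, it also bounds $m_2(\sigma)$. The resolvent identity gives $\|b^{-1}-b'^{-1}\|_1\le2\|\kappa-\kappa'\|_1$, and hence $\|\sigma-\sigma'\|_1\le C\|\kappa-\kappa'\|_1$.

Let $\chi$ be multiplication by $1_{D\setminus H}$. Define
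$$J_D=\sum_{j\ge0}(z^{-1}\chi R)^j:\ell^2(H)\to\ell^2(D),\qquad\Phi(\kappa)=(1-\chi)\,\varepsilon\nu\,J_D.$$
Since $\sigma$ preserves $\ell^2(H)$, the operator $\Phi(\kappa)$ is the compression to $\ell^2(H)$ of
$$\varepsilon\nu+\varepsilon^2\sum_{j\ge1}z^{-j}\,\nu(\chi R)^{j-1}\chi\nu .$$
It is therefore a symmetric nonnegative measure on $H$. The $j$th term of the sum is dominated by $\nu*R^{*(j-1)}*\nu$. By (6), both $|\Phi(\kappa)|$ and $m_2(\Phi(\kappa))$ are at most $\varepsilon+C\varepsilon^2$. Telescoping the products gives
$$\|\Phi(\kappa)-\Phi(\kappa')\|_1\le C\varepsilon^2\|\kappa-\kappa'\|_1.$$
So for small $\varepsilon$ the map $\Phi$ is a contraction of $\mathcal K$. From now on $\kappa$ is its fixed point. Note that $\kappa\ge\varepsilon\nu|_H$ pointwise.

### Step 2: a sum of squares

Put $L=|\kappa|-\kappa\ge0$ and
$$X_A=b-T=L+(1-T),\qquad X_D=z-R\ge1-q_1,\qquad Y=z-\kappa-\sigma.$$
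Then $z-P=X_A+X_D-Y$.

For $x\in[1,3]$ let $f_x(y)=\sum_k\mathbb P_y(\text{the }T\text{-walk first hits }0\text{ at time }k)\,x^{-k}$. Then $f_x(0)=1$, $0\le f_x\le f$, and
$$(x-T)f_x=\Big(x-\sum_ku_kx^{1-k}\Big)\delta_0.\tag{7}$$
The spectrum of $b$ lies in $[1,3]$. So we may define $J_A:\ell^2(H)\to\ell^2(A)$ by $(J_Au)(\cdot,y)=f_b(y)u$.

For both $G=A$ and $G=D$ we have
$$(J_Gu)|_H=u,\qquad X_GJ_Gu=Yu,\qquad\|J_Gu-u\|\le\tfrac12\|u\|.\tag{8}$$
For $A$ this follows from (7) and (3). For $D$ it follows from $\Phi(\kappa)=\kappa$ and $\varepsilon/(1-q_1)\le1/2$.

Let $F\in\ell^2(G)$, $u=F|_H$ and $F^\circ=F-J_Gu$. Since $F^\circ$ vanishes on $H$, (8) gives
$$\langle X_GF,F\rangle=\langle X_GF^\circ,F^\circ\rangle+\langle Yu,u\rangle.\tag{9}$$

The Bass–Serre tree of $W$ has vertices $xA$, $xD$ and edges $xH$. Root it at $A$. Each other vertex $v$ has a *base*, the edge leading towards the root, which is a subset of $v$. The bases partition $W$. So do the root and the sets $v\setminus\operatorname{base}(v)$.

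Let $F\in\ell^2(W)$. Identify each non-root vertex $v$ with $A$ or $D$ by a left translation taking its base to $H$. This defines $u_v$ and $F_v^\circ$ as above. At the root put $F^\circ_A=F|_A$ and $u_A=0$. The $F_v^\circ$ have disjoint supports, and by (8),
$$F^\circ:=\sum_vF_v^\circ=(1-\mathcal J)F\quad\text{with}\quad\|\mathcal J\|\le\tfrac12.$$
Write $X_v$ for $X_A$ or $X_D$, according to the type of $v$. Summing (9) over the vertices gives
$$\langle(z-P)F,F\rangle=\sum_v\langle X_vF_v^\circ,F_v^\circ\rangle\ge0.\tag{10}$$

### Step 3: spectral comparison

We claim that for small $\eta>0$,
$$N_{z-P}(\eta/9)\le N_{X_A}(\eta)\le16\,N_{z-P}(4\eta).\tag{11}$$
Let $\Pi=1_{[0,\eta]}(X_A)$. Since $L$ and $1-T$ commute, $\Pi\le1_{[0,\eta]}(1-T)$. By (7),
$$\|\Pi J_A\|^2\le9\,\tau\big(1_{[0,\eta]}(1-T)\,(1-T)^{-2}\big).$$
Take $\eta\le1-q_1$ so small that this is at most $1/8$.

Suppose $F\in\ell^2(W)$ and $\Pi F=0$. At a vertex of type $A$ we have $\Pi F_v^\circ=-\Pi J_Au_v$, so
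$$\|F_v^\circ\|^2\le\eta^{-1}\langle X_vF_v^\circ,F_v^\circ\rangle+\tfrac18\|u_v\|^2.$$
The same bound holds at vertices of type $D$, because $X_D\ge\eta$. Summing and using (10),
$$\tfrac14\|F\|^2\le\|F^\circ\|^2\le\eta^{-1}\langle(z-P)F,F\rangle+\tfrac18\|F\|^2.$$
Now (2) gives the first inequality in (11).

For the second, let $\psi\in\Pi\ell^2(A)$ and $F=(1-\mathcal J)^{-1}\psi$. Then $F|_A=\psi$ and $\|F\|\le2\|\psi\|$. By (10), $\langle(z-P)F,F\rangle\le\eta\|\psi\|^2$. With $E=1_{[0,4\eta]}(z-P)$ it follows that $\|(1-E)F\|\le\|\psi\|/2$. Hence
$$\|\psi\|^2=\langle F,\psi\rangle\le2\|\psi\|\,\|E\psi\|+\tfrac12\|\psi\|^2,$$
so $\|E\psi\|\ge\|\psi\|/4$. The compression $E_A$ of $E$ to $\ell^2(A)$ therefore satisfies $\Pi E_A\Pi\ge\Pi/16$. It commutes with left translations by $A$, so $\tau(E)=\tau(E_A)\ge\tau(\Pi)/16$. This proves (11).

### Step 4: conclusion

Since $A$ is amenable, $0$ lies in the spectrum of $X_A$. By (10) and (11), $z$ is the top of the spectrum of $P$. Hence $1-\omega/\rho_\omega=(z-P)/(1+z)$.

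For $X\ge0$ put $\alpha_X(t)=-\log\tau(e^{-tX})$. This function is concave and vanishes at $0$, so rescaling $t$ changes it by a bounded factor. The spectrum of a standard measure is bounded away from $0$, so $a_\omega\asymp\alpha_{z-P}$ and $a_\mu\asymp\alpha_{1-\mu}$. Taking Laplace transforms in (11) gives, for large $t$,
$$\alpha_{z-P}(t)\asymp\alpha_{X_A}(t)=\alpha_L(t)+\alpha_{1-T}(t)\asymp\alpha_L(t)+\log t.$$

Finally, $\langle LF,F\rangle=\frac12\sum_h\kappa(h)\|hF-F\|^2$. We have $L\ge c(1-\mu)$ because $\kappa\ge\varepsilon\nu|_H$. We have $L\le C(1-\mu)$ by the triangle inequality, because $H$ is undistorted and so $\kappa$ has finite second moment in the word metric of $H$. Thus $\alpha_L\asymp a_\mu$. ∎

## 5. Two competing bound states

Let $Q=\Lambda_1*\Lambda_2$, where the $\Lambda_i$ are copies of $\Lambda$ carrying copies $T_i$ of $T$. By Jolissaint [Jo], $Q$ has the rapid decay property:
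$$\|\xi\|_{\ell^2\to\ell^2}^2\le C\sum_g(1+|g|)^{C}|\xi(g)|^2.\tag{12}$$

Consider the walk that tosses a fair coin at each step and accordingly uses $T_1$ or $T_2$. Let $\zeta_n$ be the law of the proportion of steps of type 1, conditioned on being at $e$ at time $n$.

**Lemma 5.** There is $\theta>0$ such that, for large $n$, $\zeta_n[0,\frac18]\le e^{-cn}$ and
$$\int e^{sn(x-1/2)}\,d\zeta_n(x)\ge n^{-C}e^{2\theta|s|n}\qquad(|s|\le1).\tag{13}$$

*Proof.* Identify $\Lambda_1\backslash Q$ with the reduced words that do not begin in $\Lambda_1$. Let $h(w)$ be the product of the values of $f$ on the syllables of $w$. If $w$ has an even number of syllables, including zero, then $T_1h(w)=h(w)$ and $T_2h(w)=qh(w)$. If the number is odd, the roles of $T_1$ and $T_2$ are exchanged. So $\frac12(T_1+T_2)h=q_1h$, where $q_1=(1+q)/2$.

Words with $k$ syllables contribute $m^k$ to $\|h\|^2$. Thus $h\in\ell^2(\Lambda_1\backslash Q)$ by (3), and
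$$\langle T_1h,h\rangle-\langle T_2h,h\rangle=\frac{1-q}{1+m}>0.$$
Define $\theta>0$ by $\langle T_1h,h\rangle=2q_1(\frac12+2\theta)\|h\|^2$.

Put $P_s=\frac12(e^{s/2}T_1+e^{-s/2}T_2)\ge0$, acting on $\ell^2(Q)$. The Schur test with the lift of $h$ gives $\|P_0\|\le q_1$. Since $\Lambda_1$ is amenable, $\|P_s\|$ is at least the norm of $P_s$ on $\ell^2(\Lambda_1\backslash Q)$. Testing on $h$ and using convexity of the exponential gives $\|P_s\|\ge q_1e^{2\theta s}$. By symmetry, $\|P_s\|\ge q_1e^{2\theta|s|}$.

For large even $n$, (12) applied to $P_s^{n/2}$ gives $\tau(P_s^n)\ge n^{-C}\|P_s\|^n$. This extends to odd $n$ because $\tau(P_s^{n+1})\le\|P_s\|\tau(P_s^n)$. The integral in (13) equals $\tau(P_s^n)/\tau(P_0^n)$, so (13) follows.

Finally,
$$\zeta_n[0,\tfrac18]\le n^C(1+q)^{-n}\sum_{k\le n/8}\binom nk\le n^C(3/2)^{-n}e^{0.38n}\le e^{-cn}.\qquad∎$$

Say that a function $\Psi_n$ *rises* on an interval $I$ if $\Psi_n(y)-\Psi_n(x)\ge\sqrt n$ whenever $x,y\in I$ lie in its domain and $y-x\ge\theta/2$. Say that it *falls* if $-\Psi_n$ rises.

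**Lemma 6.** Let $n\to\infty$ through any set of reals. Let $\zeta_n$ be any probability measures on $[0,1]$ satisfying (13) and $\zeta_n(I)\ge1-e^{-cn}$, and suppose $\sup|\Psi_n|=o(n)$. Let $\bar x_n$ be the mean of the probability measure proportional to $e^{\Psi_n}\zeta_n$.

If the $\Psi_n$ rise on $I$, then eventually $\bar x_n\ge\frac12+\frac\theta4$. If they fall on $I$, then eventually $\bar x_n\le\frac12-\frac\theta4$.

*Proof.* In (13) choose $s>0$ with $e^{\theta sn}=2n^C$. The region $x\le\frac12+\theta$ contributes at most $e^{\theta sn}$, which is half of the lower bound. Hence $\zeta_n(x>\frac12+\theta)\ge e^{-sn/2}\ge n^{-C'}$.

After weighting by $e^{\Psi_n}$ and normalizing, the complement of $I$ still has exponentially small mass. If $\Psi_n$ rises, then $I\cap[0,\frac12+\frac\theta2]$ has weighted mass at most $2n^{C'}e^{-\sqrt n}$. This proves the first claim. The second is symmetric. ∎

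## 6. Proof of Theorem 1

Apply Theorem 3 to the irregular group $H$ of Section 3, and write $a_W=a_\omega$. Then $a_W$ satisfies (5). Let $\mu_B$ be the standard measure on $B$. On the finitely presented group
$$\Gamma_0=Q\times(W\times B)\times W^{32}$$
put
$$\mu_1=T_1\otimes(\omega^{*32}\otimes\mu_B)\otimes\delta_e,\qquad\mu_2=T_2\otimes\delta_e\otimes\omega^{\otimes32},\qquad\mu=\tfrac12(\mu_1+\mu_2).$$
The measure $\mu$ is symmetric, rational, finitely supported and generating, and $\mu\ge0$ as an operator. Write $p_n=\mu^{*n}$ and $\rho=\rho_\mu$.

Condition the walk on being at $e$ at time $n$. Given that $k$ steps use $\mu_1$, the factors other than $Q$ return with probability $\rho_\omega^{32n}e^{\Psi_n(k/n)}$, where
$$\Psi_n(k/n)=-a_W(32k)-a_B(k)-32\,a_W(n-k).$$
So the conditional law of $k/n$ is proportional to $e^{\Psi_n}\zeta_n$. This is (1) expanded in the monomials $s_1^ks_2^{n-k}$. Clearly $\sup|\Psi_n|=o(n)$. Take $I=[\frac18,1]$.

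**Times at which $\Psi_n$ falls.** Let $N=R_j^4$ and $N\le n\le2N$. By concavity and (5), the two terms involving $a_W$ total at most $128\,a_W(N)\le N^{1/2+o(1)}$. By (4), $a_B(k')-a_B(k)\ge cn^{3/5}$ whenever $k'-k\ge\theta n/2$ and $k'\le n$. So $\Psi_n$ falls for large $j$.

**Times at which $\Psi_n$ rises.** The increments $d(n)=a_W(n+1)-a_W(n)$ decrease to $0$. There are infinitely many $N$ with
$$d(2N)-d(4N)\ge N^{-0.35}.$$
Otherwise, summing over dyadic scales would give $d(n)=O(n^{-0.35})$. Then $a_W(n)=O(n^{0.65})$, contradicting (5).

Take such an $N$, and let $N\le n\le2N$ and $n/8\le k<k'\le n$. Then $32k\ge4N$ and $n-k\le2N$. Therefore
$$\Psi_n(k'/n)-\Psi_n(k/n)\ge32(k'-k)\big(d(2N)-d(4N)\big)-Cn^{3/5}.$$
If $k'-k\ge\theta n/2$, this is at least $cn^{0.65}-Cn^{0.6}$. So $\Psi_n$ rises on $I$ for large $N$.

**The ratios oscillate.** Conditioned on return at time $n$, the sequence of steps together with their types is invariant in law under cyclic shifts. Thus $\bar x_n$ is the conditional probability that the last step has type 1:
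$$\bar x_{n}=\frac1{2p_{n}(e)}\sum_g\mu_1(g)\,p_{n-1}(g).$$
By the spectral theorem, $p_{n+1}(e)/p_n(e)\to\rho$. Hence
$$r_n:=\frac1{2\rho}\sum_g\mu_1(g)\frac{p_n(g)}{p_n(e)}=\bar x_{n+1}+o(1).$$
By Lemma 6, $r_n\le\frac12-\frac\theta5$ on infinitely many intervals $[N,2N)$, and $r_n\ge\frac12+\frac\theta5$ on infinitely many others. The sum defining $r_n$ is finite, so some ratio $p_n(g)/p_n(e)$ does not converge.

The continuous-time kernel is $e^{-t}\sum_n t^np_n/n!$. Its analogue of $r_n$ is the average of $r_n$ with weights proportional to
$$\frac{(\rho t)^n}{n!}\cdot\rho^{-n}p_n(e).$$
The last factor lies between $e^{-o(n)}$ and $1$. For $\rho t=3N/2$, Poisson large deviations show that these weights concentrate on $[N,2N)$. So SRLP fails in continuous time too.

**Passing to simple random walk.** Choose an integer $M$ such that $M\mu$ is integer-valued and $M\mu(e)\ge3$. Let $F$ be a finite elementary abelian 2-group with $|F|>M$. Choose sets $F_g=F_{g^{-1}}\subset F\setminus\{0\}$ of size $M\mu(g)$, with $F_e$ containing a triple $u,v,u+v$. Let
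$$S=\{(g,y):y\in F_g\},\qquad\Gamma=\langle S\rangle\le\Gamma_0\times F.$$
The group $\Gamma$ maps onto $\Gamma_0$ with finite kernel, so it is finitely presented. The set $S$ is symmetric and its Cayley graph contains a triangle, so simple random walk is aperiodic.

This walk projects to the $\mu$-walk. If all its ratios converged, in discrete or in continuous time, then summing over the finite fibres would give SRLP for $\mu$. This contradiction proves Theorem 1. ∎

## 7. Proof of Theorem 2

All Laplacians are nonnegative. Let $M_0$ be the connected sum of two 7-tori. Give it a metric with a product neck $S^6\times(-3,3)_r$ and an isometric reflection $\iota$ that exchanges the two halves and sends $r$ to $-r$. Arrange that $M_0$ contains, outside the neck, a Euclidean ball with first Dirichlet eigenvalue below $1/4$.

The universal cover $X$ has deck group $Q$, and its necks are indexed by $Q$. Deleting the part $|r|\le1$ of every neck leaves connected *cores*. Neck $g$ joins core $g\Lambda_1$, on the side $r>0$, to core $g\Lambda_2$. Lift $\iota$ so that it preserves neck $e$.

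Let $U(r)\ge0$ be smooth, even, supported in $|r|\le1$, and equal to $1$ for $|r|\le\frac12$. For large $K$ put
$$\mathcal L=\Delta+KU\ \text{ on }X,\qquad\lambda_0=\inf\operatorname{spec}\mathcal L\in[0,\tfrac14].$$
Fix a nonzero smooth function $0\le\phi\le\frac14$, compactly supported in the part $2<r<3$ of neck $e$. Subscripts denote translates. Put $V=\sum_g\big(\phi_g-(\phi\circ\iota)_g\big)$.

The following lemma is the analogue of the norm bound in Lemma 5.

**Lemma 7.** For large $K$ there is $\theta>0$ with $\inf\operatorname{spec}(\mathcal L-sV)\le\lambda_0-2\theta|s|$ for all $s$.

*Proof.* Since $\Lambda_1$ is amenable, a periodic Schrödinger operator has the same bottom of spectrum on $X$ and on $\Lambda_1\backslash X$ [BMP]. In particular there is a positive $\Lambda_1$-invariant solution of $\mathcal Lu=\lambda_0u$. For $F\in C_c^\infty(X)$,
$$\mathcal E(F):=\langle(\mathcal L-\lambda_0)F,F\rangle=\int|\nabla(F/u)|^2u^2 .$$

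Let $-1\le\lambda<\lambda_0$. Put $\gamma=(\mathcal L-\lambda)^{-1}\phi>0$, and $G(a)=\langle\gamma,\phi_a\rangle$ for $a\in\Lambda_1$. All constants below are independent of $\lambda$. They are also independent of $K$, unless written $C_K$.

*Step 1: bounds on $\gamma$.* By Harnack's inequality and invariance, we may normalize $u$ so that $u\asymp1$ on the $\Lambda_1$-orbit of any fixed compact subset of core $\Lambda_1$. Let $e_i$ be a basis of $\Lambda_1$. Apply Poincaré's inequality to $F/u$ on the translates of a connected compact region of this core that contains the supports of $\phi$ and the $\phi_{e_i}$. This gives
$$\sum_{a\in\Lambda_1}\sum_i|\langle F,\phi_{ae_i}-\phi_a\rangle|^2\le C\mathcal E(F)\le C\langle(\mathcal L-\lambda)F,F\rangle.$$
By duality, $0\le\hat G(\xi)\le C|\xi|^{-2}$ on $[-\pi,\pi]^7$. Hence $\sum_aG(a)^2\le C$.

Harnack's inequality now gives $\gamma\le CG(a)$ on the sphere $r=2$ of neck $a\ne e$. On the sphere $r=2$ of neck $e$ it gives $c\le\gamma\le C$, once we split off the Dirichlet solution with source $\phi$ on $1<r<3$. Cauchy–Schwarz gives $\langle\gamma,\phi\circ\iota\rangle\le G(e)$, so also $\gamma\le C$ at $r=-2$. Comparison with the supersolution $\cos(r/2)$ then gives $\gamma\le C$ on the part $|r|\le2$ of neck $e$.

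*Step 2: decay through a neck.* Cut $X$ along the sphere $r=-2$ of neck $e$. Let $w$ be a positive $L^2$ solution of $\mathcal Lw=\lambda w$ on the side containing core $\Lambda_1$, continuous up to the cut. Let $w_\pm$ be its maximum on the sphere $r=\pm2$ of neck $e$.

Compare $w$ with $\cos(r/2)$ on $|r|\le2$, and then with $\cosh(r\sqrt{K-1})$ on $|r|\le\frac12$. This gives $w\le C\delta(w_-+w_+)$ on $|r|\le\frac38$, where $\delta=e^{-\sqrt{K-1}/8}$. There $w$ is subharmonic, so Caccioppoli's inequality gives the same bound for the $L^2$ norm of $\nabla w$ on $|r|\le\frac14$.

Let $\chi$ be a cutoff that increases from $0$ to $1$ across the part $|r|\le\frac14$ of neck $e$ and is locally constant elsewhere. By Harnack's inequality and Step 1,
$$w_+\le C\langle\chi w,\phi\rangle=C\langle[\Delta,\chi]w,\gamma\rangle\le C\delta(w_-+w_+).$$
So $w_+\le C\delta w_-$ for large $K$.

Since $\lambda<\lambda_0$, the maximum principle for $L^2$ solutions gives $w\le Cw_+\gamma$ beyond the sphere $r=2$. Thus on the sphere $r=2$ of neck $a\in\Lambda_1\setminus\{e\}$,
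$$w\le\ell(a)\,w_-,\qquad\text{where }\ell(a):=C\delta G(a),\quad\|\ell\|_2\le C\delta\le\tfrac12.\tag{14}$$
Transfer $\ell$ to $\Lambda_2\setminus\{e\}$ by $\iota$. Let $k(g)$ be the product of the values of $\ell$ on the syllables of $g$. By symmetry, (14) can be iterated through successive necks. In particular, $\langle\gamma,\phi_g\rangle\le C_Kk(g)$ for all $g\in Q$.

*Step 3: $\Sigma:=\sum_aG(a)\to\infty$ as $\lambda\uparrow\lambda_0$.* The quantity $\Sigma$ increases with $\lambda$. Suppose it is bounded. Then so is $\|\ell\|_1$.

We use Haagerup's argument. Multiplication by a reduced word cancels some syllables, alters at most one, and appends the rest. With weights $\ell$, the cancelling and appending operators have norm at most $\|\ell\|_2$, and the altering operator has norm at most $\|\ell\|_1$. So convolution by $k$ has norm at most
$$1+2\sum_{n\ge1}(2n+1)\|\ell\|_1\|\ell\|_2^{n-1}\le C_K.$$
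Hence the matrix $\langle(\mathcal L-\lambda)^{-1}\phi_g,\phi_{g'}\rangle$ is bounded on $\ell^2(Q)$, uniformly in $\lambda$. Dualizing and letting $\lambda\uparrow\lambda_0$ gives $\sum_g|\langle F,\phi_g\rangle|^2\le C_K\mathcal E(F)$.

Apply Poincaré's inequality to $F/u$, and Harnack's inequality to $u$, on the translates of a connected neighbourhood of a fundamental domain. This gives
$$\|F\|^2\le C_K\Big(\mathcal E(F)+\sum_g|\langle F,\phi_g\rangle|^2\Big)\le C_K\mathcal E(F),$$
contradicting the definition of $\lambda_0$.

*Step 4: an approximate bound state.* The function $h=\sum_{a\in\Lambda_1}\gamma_a$ is the $L^2$ solution of $(\mathcal L-\lambda)h=\phi$ on $\Lambda_1\backslash X$. Inner products are now taken on this quotient. We have $\langle(\mathcal L-\lambda)h,h\rangle=\langle\phi,h\rangle=\Sigma$, and we may assume $\Sigma\ge1$.

Harnack's inequality gives $h\le C\Sigma$ on the sphere $r=2$ of neck $e$. By Step 2, $h\le C\delta\Sigma$ on its sphere $r=-2$. The other necks of the quotient are indexed by the words $g$ beginning in $\Lambda_2$. On both spheres $r=\pm2$ of such a neck, $h\le C\Sigma k(g)$. The sum of $k(g)^2$ over these words is at most $C\delta^2$.

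Cauchy–Schwarz gives $\int\phi h^2\ge c\Sigma^2$. Using Harnack's inequality again, we obtain
$$\langle Vh,h\rangle\ge(c-C\delta^2)\Sigma^2,\qquad\|h\|^2\le C_K\Sigma^2.$$
Fix $K$ with $C\delta^2<c/2$. For $s>0$, test $\mathcal L-sV$ on $h$ and let $\lambda\uparrow\lambda_0$. Step 3 gives the claimed bound. The case $s<0$ follows by reflection. ∎

**The loop measure.** Let $\operatorname{Tr}$ denote the integral of the diagonal of a kernel over a bounded fundamental domain $\mathcal F$. Let $\xi(g)$ be the Hilbert–Schmidt norm of $1_{\mathcal F}e^{-t(\mathcal L-sV)/2}1_{g\mathcal F}$, where $|s|\le1$. Then
$$\|e^{-t(\mathcal L-sV)/2}\|\le\|\xi\|_{\ell^2\to\ell^2},\qquad\sum_g\xi(g)^2=\operatorname{Tr}e^{-t(\mathcal L-sV)}.$$
The Gaussian bound $\xi(g)\le Ce^{Ct-c|g|^2/t}$ shows that the terms with $|g|\ge C't$ contribute at most $e^{-t}$ to (12), for a large constant $C'$. So (12) and Lemma 7 give, for large $t$,
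$$\operatorname{Tr}e^{-t(\mathcal L-sV)}\ge t^{-C}e^{-t\lambda_0+2\theta|s|t}.$$
The spectral theorem gives $\operatorname{Tr}e^{-t\mathcal L}\le Ce^{-t\lambda_0}$.

By the Feynman–Kac formula, $\operatorname{Tr}e^{-t\mathcal L}$ is the mass of a measure on contractible loops of duration $t$ in $M_0$. This measure is invariant under rotation of time. Normalize it, and let $\zeta_t$ be the law of the time average $x$ of $\frac12+V$ along the loop. Then $\zeta_t$ is supported in $I=[\frac14,\frac34]$. By the two trace bounds it satisfies (13), with $t$ in place of $n$.

**The manifold.** Let $(Y_1,g_1)$ and $(Y_2,g_2)$ be connected normal covers of closed surfaces, with deck groups the groups $H$ and $B$ of Section 3. Put $\alpha_i(t)=-\log\operatorname{Tr}e^{-t\Delta_i}$. These functions are concave and increasing. By Pittet and Saloff-Coste [PS], large-time heat decay on a cocompact cover agrees with the return probability of the deck group, up to constants and rescaling of time. Thus $\alpha_1\asymp a_H$ and $\alpha_2\asymp a_B$ at large times.

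Let $f_\pm=\frac12\pm V$, and let $\psi>0$ be the ground state of $\Delta+KU$ on the closed manifold $M_0$. Give $X\times Y_1\times Y_2\times S^1$ the metric
$$g_X+f_+^{-1}g_1+f_-^{-1}g_2+(\psi^2f_+f_-)^2d\vartheta^2.$$
This is a normal cover of a closed manifold, with deck group $Q\times H\times B$. Its volume density relative to the product metric is $\psi^2$. On functions independent of $\vartheta$, conjugation by $\psi$ turns its Laplacian, up to an additive constant, into
$$\mathcal A=\mathcal L+f_+\Delta_1+f_-\Delta_2.$$

Apply the spectral theorem to $\Delta_1$ and $\Delta_2$, as in (1), and then the Feynman–Kac formula on $X$. A loop with time average $x$ receives the extra weight $e^{\Psi_t(x)}$, where
$$\Psi_t(x)=-\alpha_1(xt)-\alpha_2((1-x)t).$$
Invariance under rotation of time gives
$$\bar x_t=\frac{\operatorname{Tr}(f_+e^{-t\mathcal A})}{\operatorname{Tr}e^{-t\mathcal A}}.\tag{15}$$

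As in (4), $\alpha_2'(t)\ge ct^{-2/5}$. So (5) shows that $\Psi_t$ falls on $I$ at the times $t=R_j^4$, for large $j$. By (5) there are also arbitrarily large $t$ with $\alpha_1'(t)\ge t^{-0.35}$. At those times $\Psi_t$ rises on $I$, by concavity and $\alpha_2(t)=O(t^{3/5})$. By Lemma 6, $\bar x_t$ does not converge.

Fix a point $z$ of the cover. By the parabolic Harnack inequality and the monotonicity of $p_t(z,z)$, the ratios $p_t(x,y)/p_t(z,z)$ lie between positive constants, locally uniformly in $x,y$, for $t\ge2$. The kernel on functions independent of $\vartheta$ is obtained by integrating $p_t$ over the circle. If all the ratios converged, dominated convergence would therefore make (15) converge. This contradiction proves Theorem 2. ∎

## References

[Av] A. Avez, *Limite de quotients pour des marches aléatoires sur des groupes*, C. R. Acad. Sci. Paris 276 (1973).

[Ba] G. Baumslag, *Subgroups of finitely presented metabelian groups*, J. Austral. Math. Soc. 16 (1973).

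[BMP] W. Ballmann, H. Matthiesen, P. Polymerakis, *On the bottom of spectra under coverings*, Math. Z. 288 (2018).

[BS] R. Bieri, R. Strebel, *Valuations and finitely presented metabelian groups*, Proc. London Math. Soc. 41 (1980).

[Ca] D. Cartwright, *Some examples of random walks on free products of discrete groups*, Ann. Mat. Pura Appl. 151 (1988).

[Da] E. B. Davies, *Non-Gaussian aspects of heat kernel behaviour*, J. London Math. Soc. 55 (1997).

[DDG] A. Dor-On, M. Dussaule, I. Gekhtman, *Ratio-limit boundaries for random walks on relatively hyperbolic groups*, arXiv:2303.10769.

[DGP] A. Dor-On, I. Gekhtman, P. Prudnikov, *Space-time boundaries for random walks and their application to operator algebras*, arXiv:2603.05967.

[Du] M. Dussaule, *Local limit theorems in relatively hyperbolic groups II*, Compos. Math. 158 (2022).

[EZ] A. Erschler, T. Zheng, *Isoperimetric inequalities, shapes of Følner sets and groups with Shalom's property $H_{\rm FD}$*, arXiv:1708.04730.

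[Go] S. Gouëzel, *Local limit theorem for symmetric random walks in Gromov-hyperbolic groups*, J. Amer. Math. Soc. 27 (2014).

[Jo] P. Jolissaint, *Rapidly decreasing functions in reduced C\*-algebras of groups*, Trans. Amer. Math. Soc. 317 (1990).

[Ko] G. Kozma, *A graph counterexample to Davies' conjecture*, Rev. Mat. Iberoam. 30 (2014).

[Li] B. Li, *A two-ended warped product manifold does not satisfy the strong ratio limit property*, arXiv:2611.39394.

[LL] F. Ledrappier, S. Lim, *Local limit theorem in negative curvature*, Duke Math. J. 170 (2021).

[MV] R. Mazzeo, A. Vasy, *Resolvents and Martin boundaries of product spaces*, Geom. Funct. Anal. 12 (2002).

[Ol] A. Yu. Olshanskii, *On subgroup distortion in finitely presented groups*, Sb. Math. 188 (1997).

[PS] C. Pittet, L. Saloff-Coste, *On the stability of the behavior of random walks on groups*, J. Geom. Anal. 10 (2000).

[Wo] W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge University Press, 2000.
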